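\documentclass[10pt, a4paper]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\title{Polynomial Diameter for Symmetric Groups\\ from a Positive Proportion of Fixed Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for every $\delta>0$, a connected Cayley graph of $\Sym(n)$ or $\Alt(n)$ has diameter $O_\delta(n^C)$ as soon as one non-identity generator fixes $\delta n$ points. The exponent $C$ is absolute. This case of Babai's conjecture was known for $\delta\geq 0.67$ by work of Babai, Beals and Seress, and for $\delta\geq 0.37$ by work of Bamberg, Gill, Hayes, Helfgott, Seress and Spiga. We deduce the conjecture for bounded generating sets whose Schreier graphs have polynomial growth. The proof uses random words and commutators, as do Bradford and Thom to construct short laws, and combines them with an entropy estimate at a scale of slow growth. It does not use the Classification of Finite Simple Groups.
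\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{diameter} $\diam(G,S)$ of a finite group $G$ with respect to a generating set $S$ is the least $d$ such that every element of $G$ is a product of at most $d$ elements of $S\cup S^{-1}$. For symmetric and alternating groups it is conjectured to be polynomial in the degree, whatever the generators. This is known when some generator fixes a sufficiently large proportion of the points. Here we show that any positive proportion is enough.

\subsection{Statement of Results}

Throughout, $G$ is $\Sym(n)$ or $\Alt(n)$, acting on $\Omega=\{1,\ldots,n\}$, and $S$ is a generating set of $G$.

\begin{thm} \label{mainthm}
There is an absolute constant $C$ with the following property. Let $\delta>0$, and suppose that $S$ contains a non-identity element with at least $\delta n$ fixed points. Then
\[ \diam(G,S)=O_\delta(n^C). \]
\end{thm}

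Nothing is assumed about the other generators, or about their number. The substance of Theorem \ref{mainthm} is that a small proportion of fixed points can be amplified to a large one at polynomial cost.

\begin{thm} \label{ampthm}
Let $S$ be as in Theorem \ref{mainthm}, and let $n$ be sufficiently large in terms of $\delta$. Then some word of length at most $n^{35}$ in $S$ represents a non-identity element moving fewer than $n/4$ points.
\end{thm}

We have not tried to optimize the exponent. The element with many fixed points may of course be a short word in the generators. Taking powers, we obtain the following at once.

\begin{coroll} \label{cyclecor}
Suppose that $a\in S$ has at least $\delta n$ points in cycles of length $\ell$, and that $a^\ell\neq1$. Then $\diam(G,S)=O_\delta(n^{C+1})$.
\end{coroll}

More generally, along a sequence of generating sets of superpolynomial diameter, every non-identity element of polynomial length must have only $o(n)$ fixed points. This yields diameter bounds under hypotheses which do not mention fixed points.

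\begin{coroll} \label{growthcor}
Suppose that $|S|\leq d$, and that every ball of radius $\rho\geq1$ in the Schreier graph of $S$ on $\Omega$ has at most $d\rho^d$ points. Then $\diam(G,S)=O_d(n^{C+1})$.
\end{coroll}

We also record a consequence for laws.

\begin{coroll} \label{lawcor}
There is a non-trivial word $w\in F_2$ of length $O_\delta(n^{2C+7})$ such that $w(a,b)=1$ whenever $a,b$ generate $\Sym(n)$ or $\Alt(n)$ and $a$ has at least $\delta n$ fixed points.
\end{coroll}

We do not prove the diameter conjecture for arbitrary generating sets. Our argument is also not an algorithm, since it applies the pigeonhole principle to sets of superpolynomial size.

\subsection{Background}

The conjecture that $\diam(G,S)=n^{O(1)}$ is the alternating case of Babai's conjecture on finite simple groups \cite{BabSer}. The best general bound in the literature is
\[ \exp\big(O(\log(n)^4\log\log(n))\big), \]
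due to Helfgott and Seress \cite{HelSer}. See \cite{EMST} for a recent account, and for consequences of the conjecture. Polynomial bounds hold for almost all pairs of generators \cite{BabHay,HSZ}. For generating sets subject to a condition on a single element, the basic result is due to Babai, Beals and Seress. They require a generator fixing $67\%$ of the points, and we shall use the following weaker form.

\begin{thm}[\cite{BBS}] \label{BBSthm}
There is an absolute constant $C_0$ such that $\diam(G,S)=O(n^{C_0})$ whenever $S$ contains a non-identity element moving at most $n/4$ points.
\end{thm}

Bamberg, Gill, Hayes, Helfgott, Seress and Spiga \cite{Bam} lowered $67\%$ to $37\%$, which to our knowledge is the best previous threshold. Both proofs repeatedly substitute random conjugates of the given element into a fixed word. This increases the proportion of fixed points only if that proportion already exceeds a critical value depending on the word. Theorem \ref{mainthm} settles the question, left open by these works, of whether a threshold is needed at all.

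\subsection{Outline of the Proof}

Our commutator step parallels one in the construction of short laws by Bradford and Thom \cite{BraTho}, which builds on that of Kozma and Thom \cite{KozTho}. There, short random words stand in for uniformly random elements, and give rise to words which each vanish on a modest set. These words are then merged by commutators, because a commutator vanishes wherever either of its entries does.

We use commutators similarly, with fixed sets in place of vanishing sets. The permutation $y\nu y^{-1}\nu^{-1}$ fixes a point $x$ provided that
\begin{equation} \label{commeqn}
x,\,x\nu\in\Fix(y) \qquad\text{or}\qquad x,\,xy\in\Fix(\nu).
\end{equation}
So if $\nu$ \emph{preserves} a set fixed by $y$, the commutator fixes that set and acquires further fixed points from $\nu$. For laws the corresponding invariance is automatic, since kernels are normal. For a random conjugate $\nu$ of our generator it fails badly, and this is the source of the earlier thresholds.

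Our main task is therefore to find many elements which almost preserve a given fixed set. Since $\log|G|\leq n\log n$, there is a polynomial radius $r$ beyond which balls grow slowly. Let $e^h$ be the size of the ball of radius $r$. We show that its elements are nearly determined by their values on $O(h/\log n)$ random points. On the other hand, asking a conjugate of our generator to fix that many suitably chosen points costs only a factor $e^{o(h)}$. If the fixed sets of these conjugates did not cluster, we could build a long chain of large stabilizers, contradicting slow growth.

Several devices are borrowed. Stabilizer chains inside a ball, and the counting of conjugates by means of a subgroup with a large orbit, come from Helfgott and Seress \cite{HelSer}, following Babai \cite{Bab} and Pyber \cite{Pyb}. Lemma \ref{onesubgrplem} uses dependent random choice (see \cite{FoxSud}). The induction in Proposition \ref{shuffleprop} is in the style of the martingale method of Lu and Yau \cite{LuYau}. The appendix uses the principle that conditioning on a few random coordinates makes the others nearly independent, as in \cite{RagTan}.

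In Section \ref{PrelimSect} we construct our random words and study the resulting random conjugates. In Section \ref{InvSect} we prove the clustering statement, Proposition \ref{clusterprop}. Section \ref{ProofSect} contains the commutator argument and the proofs of the corollaries. The entropy estimate, Proposition \ref{entropyprop}, is proved in the appendix.

\section{Preliminaries and Random Conjugates} \label{PrelimSect}

\subsection{Notation}

Permutations act on the right, and $y^x=x^{-1}yx$. We write $\Fix(y)$ for the fixed set of a permutation or subgroup $y$, and $\supp(y)$ for its complement. For $E\subseteq G$ and a tuple $\Sigma$ of points, $\Sigma E$ is the set of images of $\Sigma$ under $E$, and $E_{(\Sigma)}$ is the set of elements of $E$ fixing every entry of $\Sigma$. We put $y^E=\{y^x:x\in E\}$. The ball of radius $\rho$ about $1$ in the word metric of $S$ is $B(\rho)$. Logarithms are natural, and $L=\log n$.

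We fix $0<\delta\leq1/2$ and a non-identity $g\in S$ with $|\Fix(g)|\geq\delta n$. A \emph{constant} is a positive number which may depend on $\delta$ and on constants chosen earlier, but not on $n$ or $S$. The same applies to the implied constants and rates in $O(\cdot)$ and $o(\cdot)$. Constants called $T$ or $M$ are integers, and $n$ is large in terms of all constants.

We prove Theorem \ref{ampthm} by contradiction. Until its proof is complete, and in the appendix, we assume:
\begin{equation} \label{hyp}
\text{every non-identity element of $B(n^{35})$ moves at least $n/4$ points.}
\end{equation}
In particular $\varphi=|\Fix(g)|/n$ lies in $[\delta,3/4]$.

\subsection{Random Walks}

Recall that if a lazy symmetric Markov chain on $N$ states has spectral gap $\gamma$, then its $s$-step transition probabilities are within $e^{-\gamma s}$ of $1/N$.

\begin{lem} \label{walklem}
Let a group with $d$ generators act transitively on a set of size $N$. The lazy simple random walk on this set has spectral gap at least $1/(4dN^2)$.
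\end{lem}

\begin{proof}
A real function with sum $0$ and sum of squares $1$ takes two values differing by at least $N^{-1/2}$. Join the two points by a path of fewer than $N$ edges, each of transition probability at least $1/4d$, and apply Cauchy--Schwarz.
\end{proof}

Call a random permutation $u$ \emph{$(k,\theta)$-uniform} if, for any two $k$-tuples $\Sigma,\Sigma'$ of distinct points, $\PP[\Sigma u=\Sigma']$ is within a factor $1\pm\theta$ of its value for a uniform element of $\Sym(n)$. The same then holds for shorter tuples.

The set $S$ has a generating subset of size at most $\log_2 n!$. Applying Lemma \ref{walklem} to $10$-tuples, we obtain a $(10,n^{-10})$-uniform random element $v$ of $B(n^{22})$. The fixed points of $g$ allow us to pass from bounded to logarithmic tuples. Let
\[ k=\big\lfloor L/(2\log(2/\delta))\big\rfloor . \]

\begin{propn} \label{shuffleprop}
There is a $(k,1/n)$-uniform random element of $B(n^{27})$.
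\end{propn}

\begin{proof}
Let $0\leq i<k$. Call an $i$-tuple $\Sigma$ of distinct points \emph{good} if, for all distinct $y,z$ outside $\Sigma$,
\[ \PP[\,g^v\text{ fixes $\Sigma$ and maps $y$ to $z$}\,]\geq n^{-5/2}/4. \]
We first show that at least three quarters of all $\Sigma$ are good.

Put $F=\Fix(g)$, and fix $p\in\supp(g)$ and distinct points $y,z$. Condition $v$ on the event that $pv=y$ and $pgv=z$, which has probability at least $1/2n^2$. Then $g^v$ maps $y$ to $z$ and fixes $Fv\subseteq\Omega'=\Omega\setminus\{y,z\}$. For an $i$-subset $\Sigma$ of $\Omega'$, let $\pi(\Sigma)$ be the conditional probability that $\Sigma\subseteq Fv$. Put $\psi(x)=\binom{x}{i}/\binom{n-2}{i}$. Averaging over $\Sigma$,
\[ \EE\,\pi=\psi(|F|)=:\mu\geq(\delta/2)^k\geq n^{-1/2},\qquad \EE\,\pi^2=\EE\,\psi(I), \]
where $I$ is the size of the intersection of two independent copies of $Fv$. Let $I_0$ be the corresponding hypergeometric variable for exactly uniform $v$. In that case $\pi$ is constant, so $\EE\,\psi(I_0)=\mu^2$.

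For $a\leq8$, the moment $\EE I^a$ is the sum of $\PP[x_1,\ldots,x_a\in Fv]^2$ over all $x_1,\ldots,x_a$. It therefore differs from $\EE I_0^a$ by $O(n^{a-10})$, and the same holds for the moments about $x_0=\EE I_0$. Also $\EE(I_0-x_0)^8=O(n^4)$. On $[0,n-2]$ the polynomial $\psi$ is a product of $i$ linear factors of absolute value at most $1$ and slope at most $2/n$, so $|\psi^{(a)}|\leq(2k/n)^a$. Taylor expansion about $x_0$, with remainder of order $8$, gives
\[ \Var(\pi)=\EE\,\psi(I)-\EE\,\psi(I_0)=O(k^8n^{-4}). \]
Thus $\pi(\Sigma)<\mu/2$ for a proportion $O(k^8n^{-3})$ of the $\Sigma$. A union bound over $y,z$ proves our assertion about good tuples.

Now drop the conditioning. For a real function $f$ on the $i$-tuples of distinct points, with the uniform measure, let $\mathcal{E}(f)=\EE(f(\Sigma)-f(\Sigma g^v))^2$. We show by induction that $\Var(f)\leq\Lambda_i\mathcal{E}(f)$, where $\Lambda_0=0$ and $\Lambda_{i+1}=2\Lambda_i+4n^2$.

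Among functions of $(i+1)$-tuples $(\Sigma,y)$, those depending only on $\Sigma$ form a $G$-invariant subspace, to which the inductive hypothesis applies. So we may assume that $f$ is orthogonal to this subspace, that is, $\EE_yf(\Sigma,y)=0$ for every $\Sigma$. Put $N(\Sigma)=(\EE_yf(\Sigma,y)^2)^{1/2}$. The triangle inequality gives $\mathcal{E}(N)\leq\mathcal{E}(f)$. Keeping only the transitions which fix a good $\Sigma$ gives
\[ \mathcal{E}(f)\geq\tfrac14 n^{-5/2}\cdot2(n-i)\,\EE[1_{\rm good}N^2]\geq n^{-2}\,\EE[1_{\rm good}N^2]. \]
By Cauchy--Schwarz, $(\EE N)^2\leq2\,\EE[1_{\rm good}N^2]+\frac12\EE N^2$. Hence
\[ \tfrac12\Var(f)=\tfrac12\EE N^2\leq\Var(N)+2\,\EE[1_{\rm good}N^2]\leq(\Lambda_i+2n^2)\,\mathcal{E}(f), \]
completing the induction.

We have $\Lambda_k\leq2^{k+2}n^2\leq n^3$. So the lazy walk on $k$-tuples with steps $(g^v)^{\pm1}$ has spectral gap at least $1/4n^3$. The product of $n^4$ steps is the required element.
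\end{proof}

We call a random element with this distribution a \emph{shuffle}. Different shuffles are always taken to be independent.

\begin{lem} \label{momentlem}
Let $A,A'\subseteq\Omega$, let $y\in G$, and let $u$ be a shuffle. With probability $1-O(n^{-1/2})$:
\begin{itemize}
\item[(i)] $|A\cap A'u|$ is within $n^{3/4}$ of $|A||A'|/n$;
\item[(ii)] the number of $p\in\supp(y)$ with $pu\in A$ and $pyu\in A'$ is within $n^{3/4}$ of $|\supp(y)||A||A'|/n^2$.
\end{itemize}
\end{lem}

\begin{proof}
Each quantity is a sum of at most $n$ indicators, with mean within $O(1)$ of the stated value. Two indicators involving the images of disjoint sets of points have covariance $O(1/n)$, and there are $O(n)$ other pairs. So the variance is $O(n)$, and Chebyshev's inequality applies.
\end{proof}

\subsection{Orbits of Random Conjugates}

\begin{propn} \label{orbitprop}
There is a constant $t$ with the following property. If $y\in G$ moves at least $n/4$ points and $u_1,\ldots,u_t$ are shuffles, then with probability at least $3/4$ the group $\langle y^{u_1},\ldots,y^{u_t}\rangle$ has an orbit of size at least $(1-\delta/10)n$.
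\end{propn}

\begin{proof}
Let $q$ be a large integer constant, and put $t=2q+1$, $\ell=\lceil L/\log q\rceil$ and $\sigma=|\supp(y)|/n$. We take $q$ large enough that $4\ell\leq k$ and $16^\ell\leq n^{1/20}$. Consider the $q^\ell$ positive words of length $\ell$ whose letters are taken alternately from $y^{u_1},\ldots,y^{u_q}$ and from $y^{u_{q+1}},\ldots,y^{u_{2q}}$. Fix $x\in\Omega$. Call a word \emph{moving} if, when it is applied to $x$, every letter moves the current point.

We claim that two words whose longest common prefix has length $i\leq\ell$ are both moving with probability
\[ (1+o(1))\,\sigma^{2\ell-i}, \]
and that two distinct words are both moving and end at the same point with probability $O(\ell^2/n)$.

These events are decided by at most $4\ell$ adaptive queries to the $u_a^{\pm1}$, so we may compute with uniform permutations. Follow the first word, and then the second from the point where they branch, stopping if a letter fails to move. To apply $y^{u_a}$ to $p$ we reveal $p'=pu_a^{-1}$ and, if $p'\in\supp(y)$, then $p'yu_a$. Say that an accident occurs if the latter value was already revealed, or is a point already visited. Until an accident occurs, $pu_a^{-1}$ is always a fresh query, because consecutive letters are different and so are the two letters at the branch. Thus each step moves with probability $\sigma+O(\ell/n)$, and causes an accident with probability $O(\ell/n)$. Since $\sigma^{2\ell}\geq n^{-1/20}$, the claim follows.

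Let $N$ be the number of moving words. By the claim,
\[ \EE N=(1+o(1))(q\sigma)^\ell,\qquad \EE N^2\leq(1+o(1))\sum_{i=0}^{\ell}(q\sigma)^{2\ell-i}\leq(1+o(1))\frac{(q\sigma)^{2\ell}}{1-4/q}. \]
So $N\geq(q\sigma)^\ell/3$ with probability at least $1-20/q$. The number $N'$ of ordered pairs of distinct moving words with the same endpoint is at most $q^{2\ell}\ell^3/n$ with probability $1-o(1)$. When both bounds hold, the number of distinct endpoints is at least $N^2/(N+N')\geq n^{9/10}$.

By Markov's inequality, with probability at least $9/10$, all but $210n/q\leq\delta n/10$ points lie in orbits of $\langle y^{u_1},\ldots,y^{u_{2q}}\rangle$ of size at least $n^{9/10}$. There are at most $n^{1/5}$ pairs of such orbits. By Lemma \ref{momentlem} (ii), with probability $1-o(1)$ the last generator $y^{u_t}$ joins every pair.
\end{proof}

\begin{lem} \label{classlem}
Suppose that $K=\langle y^{u_1},\ldots,y^{u_t}\rangle$ has an orbit of size greater than $3n/4$, and let $E\subseteq B(n^{35}/2)$. Then the map $x\mapsto(y^{u_1x},\ldots,y^{u_tx})$ is at most $n$-to-one on $E$. In particular $|y^{u_aE}|\geq(|E|/n)^{1/t}$ for some $a$.
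\end{lem}

\begin{proof}
Let $p$ lie in the large orbit. Suppose that $x,x'$ have the same image under the map, and that $px=px'$. Then $x'x^{-1}$ centralizes $K$ and fixes $p$, so it fixes the whole orbit. By (\ref{hyp}), $x=x'$.
\end{proof}

By Proposition \ref{orbitprop} and Lemma \ref{momentlem} (i), we may now fix conjugates $g_1,\ldots,g_t\in B(n^{28})$ of $g$ such that $K_0=\langle g_1,\ldots,g_t\rangle$ has an orbit $\Gamma_0$ and a fixed set $\Phi=\Fix(K_0)$ satisfying
\[ |\Gamma_0|\geq(1-\delta/10)n,\qquad |\Phi|\geq\beta n,\qquad\text{where }\beta=\delta^t/2. \]

\section{Almost Invariant Sets} \label{InvSect}

\subsection{A Scale of Slow Growth}

Let $r$ maximize $\log|B(r)|/\sqrt{r}$ among the integers $r\geq n^{31}$, and put
\[ h=\log|B(r)|,\qquad j=\lceil h/L\rceil. \]
Then $r\leq n^{31}(\log n!)^2\leq n^{34}$, and
\begin{equation} \label{slow}
\log|B(Tr)|\leq\sqrt{T}\,h\qquad\text{for every integer }T\geq1.
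\end{equation}
For constant $T$ we have $Tr\leq n^{35}/2$, so (\ref{hyp}) and Lemma \ref{classlem} are available in $B(Tr)$. Proposition \ref{shuffleprop} gives $h\geq kL/2$. Consequently $j\to\infty$, $jL\leq2h$, and both $L$ and $j$ are $o(h)$.

The goal of this section is the following result.

\begin{propn} \label{clusterprop}
Let $T,\alpha,\eps$ be constants. Every $E\subseteq B(Tr)$ with $\log|E|\geq\alpha h$ has a subset $E'$ with $\log|E'|\geq\log|E|-o(h)$ such that
\[ |\Phi x\,\triangle\,\Phi x'|\leq\eps n\qquad\text{for all }x,x'\in E'. \]
\end{propn}

We shall play (\ref{slow}) against the usual lower bound from a stabilizer chain.

\begin{lem} \label{chainlem}
Let $\Sigma_1,\ldots,\Sigma_N$ be tuples, and let $A_i\subseteq B(\rho)$ consist of elements fixing $\Sigma_1,\ldots,\Sigma_{i-1}$. Then $|B(N\rho)|\geq\prod_i|\Sigma_iA_i|$.
\end{lem}

\begin{proof}
Choose one representative in $A_i$ for each image of $\Sigma_i$. A product $a_N\cdots a_1$ of representatives sends $\Sigma_1$ to $\Sigma_1a_1$, and so determines $a_1$. Cancel $a_1$ and repeat.
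\end{proof}

The next proposition is proved in Appendix \ref{theappendix}. Entries of random tuples are independent from now on, so repetitions are allowed.

\begin{propn} \label{entropyprop}
For all constants $T,\eta$ there is a constant $M$ such that, for every non-empty $E\subseteq B(Tr)$ and for $\Sigma$ uniform in $\Omega^{Mj}$,
\[ \EE\log|\Sigma E|\geq\log|E|-\eta h. \]
\end{propn}

\begin{coroll} \label{basecor}
For all constants $T,\eta$ there are constants $M$ and $\eps_0<1/2$ with the following property. If $U\subseteq\Omega$ has size at least $(1-\eps_0)n$ and $\Sigma$ is uniform in $U^{Mj}$, then $|B(Tr)_{(\Sigma)}|\leq e^{\eta h}$ with probability at least $0.99$.
\end{coroll}

\begin{proof}
Put $\eta'=\eta/400$, and let $M'$ be given by Proposition \ref{entropyprop} for $2T$ and $\eta'$. Let $\Sigma_1,\ldots,\Sigma_N$ be independent and uniform in $\Omega^{M'j}$, and let $\Sigma_0$ be their concatenation. Let $A_i$ be the set of elements of $B(2Tr)$ fixing $\Sigma_1,\ldots,\Sigma_{i-1}$. By (\ref{slow}) and Lemma \ref{chainlem},
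\[ \sqrt{2NT}\,h\geq\sum_{i=1}^N\EE\log|\Sigma_iA_i|\geq N\big(\EE\log|B(2Tr)_{(\Sigma_0)}|-\eta'h\big). \]
For a large constant $N$ this gives $\EE\log|B(2Tr)_{(\Sigma_0)}|\leq2\eta'h$. Put $M=NM'$.

We obtain $\Sigma$ from $\Sigma_0$ by replacing each entry outside $U$ with a fresh uniform point of $U$. Suppose that $b$ entries are replaced. Sorting the elements of $B(Tr)_{(\Sigma)}$ by their values on these entries, we find that $|B(Tr)_{(\Sigma)}|\leq n^b|B(2Tr)_{(\Sigma_0)}|$. Now $L\,\EE b\leq2\eps_0Mh$. So for small $\eps_0$ we have $\EE\log|B(Tr)_{(\Sigma)}|\leq\eta h/100$, and Markov's inequality applies.
\end{proof}

\subsection{Subgroups with a Large Orbit}

For a subgroup $K\geq K_0$, let $\Gamma(K)$ be the orbit of $K$ containing $\Gamma_0$, and let $Q(K)$ be the set of points lying neither in $\Gamma(K)$ nor in $\Fix(K)$. Note that $\Fix(K)\subseteq\Phi$. We cover most of $\Phi$ by fixed sets of subgroups for which $\Gamma(K)$ is almost everything and $Q(K)$ is negligible.

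\begin{lem} \label{coverlem}
For every constant $\eps<1$ there are boundedly many subgroups $K_1,\ldots,K_m\geq K_0$, each generated by boundedly many elements of $B(n^{28})$, and a constant $c$, such that:
\begin{itemize}
\item[(i)] $|\Gamma(K_a)|\geq(1-\eps)n$ and $|\Fix(K_a)|\geq cn$ for $1\leq a\leq m$;
\item[(ii)] $\big|\Phi\setminus\bigcup_{a=1}^m\Fix(K_a)\big|+\sum_{a=1}^m|Q(K_a)|\leq\eps n$.
\end{itemize}
\end{lem}

\begin{proof}
Let $x,x'$ be distinct points outside $\Gamma_0$, and let $u$ be a shuffle. Up to an error $O(1/n)$ in total variation, the images of $x$ and $x'$ under $g^u$ are independent, each being the point itself with probability $\varphi$ and uniform otherwise. So the probability that both images lie outside $\Gamma_0$ is at most
\[ (\varphi+\delta/10)^2+O(1/n)\leq0.95\,\varphi, \]
using $\delta\leq\varphi\leq3/4$.

Let $K=\langle K_0,g^{u_1},\ldots,g^{u_s}\rangle$, for shuffles $u_1,\ldots,u_s$ and a large constant $s$. If $x\in Q(K)$, then one of the $t+s$ generators moves $x$ to a different point $x'$. Both points lie outside $\Gamma_0$, and so do their images under all the other random generators. Hence
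\[ \EE|Q(K)|\leq(t+s)(0.95\,\varphi)^{s-1}n. \]
Each point of $\Phi$ lies in $\Fix(K)$ with probability $\varphi^s+o(1)$. By Lemma \ref{momentlem} (i), $|\Fix(K)|=\varphi^s|\Phi|+o(n)$ with probability $1-o(1)$.

Take $m=\lceil\varphi^{-s}\log(10/\eps)\rceil$ independent copies of $K$. The first term in (ii) has expectation at most $(\eps/10+o(1))n$. For large $s$ the sum has expectation at most $\eps n/10$, because $(t+s)0.95^s\to0$. So with probability at least $1/2$ the left side of (ii) is at most $\eps n/2$. If moreover $(3/4)^s\leq\eps/4$, some outcome also satisfies (i), with $c=\delta^s\beta/2$.
\end{proof}

\subsection{Translates of a Fixed Set}

\begin{lem} \label{onesubgrplem}
For all constants $T,\alpha$ there is a constant $\eps_0$ such that the following holds for all constants $c,\eps_1$. Let $K\geq K_0$ be generated by boundedly many elements of $B(n^{28})$. Put $F=\Fix(K)$ and $\Gamma=\Gamma(K)$, and suppose that $|F|\geq cn$ and $|\Gamma|\geq(1-\eps_0/2)n$. Let $E\subseteq B(Tr)$ satisfy $\log|E|\geq\alpha h$. Then there are $x_0\in E$ and $E'\subseteq E$, with $\log|E'|\geq\log|E|-o(h)$, such that
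\[ |Fx\cap\Gamma x_0|<\eps_1n\qquad\text{for all }x\in E'. \]
\end{lem}

\begin{proof}
Put $T'=4T+2$ and $\eta=\alpha/8t$, and let $M,\eps_0$ be given by Corollary \ref{basecor} for $T'$ and $\eta$. We may assume that $\eps_1<1$. Choose an integer constant $m$ with $(1-\eps_1/2)^m\leq\eps_0/200$, and put $J=4mMj$. By Lemma \ref{walklem}, a walk of $n^3$ steps in the generators of $K$ gives a random element $W$ of $K\cap B(r)$ with $\PP[pW=p']\geq1/2n$ for all $p,p'\in\Gamma$.

Starting from $E_1=E$, we try to construct $J$-tuples $\Sigma_1,\ldots,\Sigma_N$, for a large constant $N$, such that the sets
\begin{align*}
E_{i+1}&=\{x\in E_i:\text{every entry of $\Sigma_i$ lies in }Fx\},\\
A_i&=\{w^x:w\in K\cap B(2r),\ x\in E_i\}
\end{align*}
satisfy
\begin{equation} \label{stepeqn}
|E_{i+1}|\geq\tfrac12c^J|E_i|,\qquad \log|\Sigma_iA_i|\geq\frac{\alpha h}{4m(t+1)}.
\end{equation}
The elements of $A_i$ lie in $B((2T+2)r)$ and fix $\Sigma_1,\ldots,\Sigma_{i-1}$. If the construction were completed, Lemma \ref{chainlem} and (\ref{slow}) would give
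\[ \frac{N\alpha}{4m(t+1)}\leq\sqrt{N(2T+2)}, \]
which is false for large $N$. So the construction fails at some stage $i\leq N$. At that stage
\[ \log|E_i|\geq\log|E|-O(j)=\log|E|-o(h). \]

If at least a tenth of the pairs $(x,x')\in E_i^2$ satisfy $|Fx\cap\Gamma x'|<\eps_1n$, then averaging over $x'$ provides $x_0$ and $E'$. Suppose not. We show that the construction can be continued, which is a contradiction.

Choose $X$ uniformly from $E_i$, and then $\Sigma_i=(z_1,\ldots,z_J)$ uniformly from $(FX)^J$. Let $W_1,\ldots,W_m$ be independent copies of $W$. Any particular tuple is chosen with probability $|E_{i+1}|/(|E_i||F|^J)$, and there are $n^J$ tuples. So the first inequality in (\ref{stepeqn}) fails with probability at most $1/2$.

For $x\in E_i$, let $\Delta(x)$ be the concatenation of the tuples $\Sigma_iW_a^x$ for $1\leq a\leq m$. Call $x$ \emph{rigid} if $|B(T'r)_{(\Delta(x))}|\leq e^{\eta h}$. We claim that an independent uniform $X'\in E_i$ is rigid with probability at least $0.85$.

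With probability at least $0.9$, the set $D=FXX'^{-1}\cap\Gamma$ has size at least $\eps_1n$. Condition on such $X$ and $X'$. Each point of $\Gamma$ lies in $DW_a$ with probability at least $\eps_1/2$. By the choice of $m$, the set
\[ U=\bigcup_{a=1}^mDW_aX' \]
has size at least $(1-\eps_0)n$ with probability at least $0.99$. Condition also on such $W_1,\ldots,W_m$, and choose $a_1,\ldots,a_J\in\{1,\ldots,m\}$ independently and uniformly. The $J$ points $z_bX'^{-1}W_{a_b}X'$ are entries of $\Delta(X')$. They are independent, and each takes any given value in $U$ with probability at least $1/mn$. Their common law is thus a mixture in which the uniform measure on $U$ has weight $1/2m$. As $J/2m=2Mj$ and $j\to\infty$, with probability $1-o(1)$ they include $Mj$ independent uniform points of $U$. The claim now follows from Corollary \ref{basecor}.

By the claim, with probability at least $0.7$, at least half of the elements of $E_i$ are rigid. Fix an outcome for which this and the first inequality in (\ref{stepeqn}) both hold. To each $x\in E_i$ attach the list of tuples
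\[ \Sigma_iW_a^x,\quad \Sigma_i(W_ag_b)^x\qquad(1\leq a\leq m,\ 1\leq b\leq t). \]
All of these lie in $\Sigma_iA_i$. The list determines $\Delta(x)$, and also the values of every $g_b^x$ on $\Delta(x)$. So if $x'$ has the same list as $x$, then
\[ g_b^{x'}(g_b^x)^{-1}\in B(T'r)_{(\Delta(x))}\qquad\text{for all }b. \]
By Lemma \ref{classlem}, the list of a rigid element is therefore shared by at most $ne^{t\eta h}$ elements of $E_i$. It follows that
\[ |\Sigma_iA_i|^{m(t+1)}\geq\frac{|E_i|}{2ne^{t\eta h}}\geq e^{\alpha h/4}, \]
which is the second inequality in (\ref{stepeqn}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{clusterprop}]
Let $\eps_0$ be given by Lemma \ref{onesubgrplem} for $T$ and $\alpha/2$. Apply Lemma \ref{coverlem} with $\eps'=\min(\eps_0/2,\eps/10)$ to obtain $K_1,\ldots,K_m$, and put $F_a=\Fix(K_a)$. Now apply Lemma \ref{onesubgrplem} with $\eps_1=\eps'/m$ to each $K_a$ in turn, passing to a subset every time. The final set $E'$ satisfies $\log|E'|\geq\log|E|-o(h)$. For each $a$ there is an element $x_a$ such that
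\[ |F_ax\setminus F_ax_a|\leq\eps_1n+|Q(K_a)|\qquad\text{for all }x\in E'. \]
All translates of $F_a$ have the same size, so $|F_ax\setminus F_ax'|\leq2\eps_1n+2|Q(K_a)|$ for $x,x'\in E'$. Summing over $a$ and using Lemma \ref{coverlem} (ii), we obtain $|\Phi x\setminus\Phi x'|\leq5\eps'n\leq\eps n/2$.
\end{proof}

\section{Completing the Proof of Theorem \ref{mainthm}} \label{ProofSect}

We can now supply the invariance needed in (\ref{commeqn}).

\begin{proof}[Proof of Theorem \ref{ampthm}]
Put $R=\lceil10/\beta^2\rceil+1$. For a constant $\eps$, define
\[ \theta_0=0,\quad\theta_{i+1}=2\theta_i+(2i+4)\eps,\qquad T_0=1,\quad T_{i+1}=2T_i+44. \]
Choose $\eps$ so small that $\theta_R\leq\beta^2/10$.

We first find many elements which fix almost all of $\Phi$. By Proposition \ref{orbitprop} and Lemma \ref{classlem}, $|g_1^{B(2r)}|\geq(e^h/n)^{1/t}$. Choose one conjugating element in $B(2r)$ for each of these conjugates. Apply Proposition \ref{clusterprop} to the set so chosen, and let $x_0$ lie in the resulting subset $E'$. Then
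\[ V=\{g_1^{xx_0^{-1}}:x\in E'\}\subseteq B(9r) \]
satisfies $\log|V|\geq h/2t$. Since $g_1^{xx_0^{-1}}$ fixes $\Phi xx_0^{-1}$ pointwise, every element of $V$ moves at most $\eps n$ points of $\Phi$.

We now construct, for $0\leq i\leq R$, a non-identity element $y_i\in B(T_ir)$ and a set $Z_i\subseteq\Omega$ such that:
\begin{itemize}
\item[(a)] $Z_i$ is a union of $i$ sets of the form $\Phi v\cap\Phi v'$, with $v,v'\in B(T_ir)$;
\item[(b)] $y_i$ moves at most $\theta_in$ points of $Z_i$;
\item[(c)] $|Z_i|\geq i\beta^2n/10$.
\end{itemize}
For $i=R$ condition (c) is absurd, so this will refute (\ref{hyp}).

Take $y_0=g$ and $Z_0=\emptyset$. Suppose that $y=y_i$ and $Z=Z_i$ have been constructed. By (\ref{hyp}), $y$ moves at least $n/4$ points. With positive probability, $t$ shuffles satisfy the conclusion of Proposition \ref{orbitprop} for $y$, and each of them satisfies Lemma \ref{momentlem} (ii) with $A=A'=\Phi$. By Lemma \ref{classlem}, one of them, say $u$, has the following two properties, where $\Phi'=\Phi u^{-1}$:
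\begin{equation} \label{gaineqn}
\log|y^{uV}|\geq h/3t^2,\qquad|\Phi'\cap\Phi'y^{-1}\cap\supp(y)|\geq\beta^2n/5.
\end{equation}

Choose $E\subseteq uVu^{-1}$, with $\log|E|\geq h/3t^2$, such that the conjugates $y^w$ for $w\in E$ are distinct. Apply Proposition \ref{clusterprop} to $vE$ for each of the $2i$ elements $v$ occurring in (a), shrinking $E$ every time. This reduces $\log|E|$ by only $o(h)$. So there remain distinct $w,w'\in E$, and they satisfy $|Zw\,\triangle\,Zw'|\leq2i\eps n$. The element $\nu=ww'^{-1}\in B(22r)$ does not commute with $y$. It moves at most $2\eps n$ points of $\Phi'$, and $|Z\nu\,\triangle\,Z|\leq2i\eps n$. Put
\[ y_{i+1}=y\nu y^{-1}\nu^{-1}\neq1,\qquad Z_{i+1}=Z\cup(\Phi'\cap\Phi'y^{-1}). \]

Then $y_{i+1}\in B(T_{i+1}r)$, and (a) holds. The first alternative of (\ref{commeqn}) holds for all but $(2\theta_i+2i\eps)n$ points of $Z$. The second holds for all but $4\eps n$ points of $\Phi'\cap\Phi'y^{-1}$. This gives (b). Finally $|Z\cap\supp(y)|\leq\theta_in\leq\beta^2n/10$, so (\ref{gaineqn}) gives (c).
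\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Bounded values of $n$ are absorbed by the implied constant. For large $n$, adjoin to $S$ the element given by Theorem \ref{ampthm} and apply Theorem \ref{BBSthm}. We may take $C=C_0+35$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{growthcor}]
Otherwise there is a sequence of examples with $n\to\infty$ and $\diam(G,S)/n^{C+1}\to\infty$. Regard the groups as quotients of the free group $F_d$. Pass to a subsequence along which every word is eventually trivial or eventually non-trivial, and let $\Lambda$ be the quotient of $F_d$ by the words of the first kind.

By Theorem \ref{mainthm}, each word of the second kind has $o(n)$ fixed points. So for fixed $\rho$ and large $n$, some point is moved by all such words of length at most $2\rho$. The ball of radius $\rho$ in $\Lambda$ then injects into a ball of the Schreier graph, and has at most $d\rho^d$ elements. By Gromov's theorem \cite{Gro}, a finitely generated group of polynomial growth is virtually nilpotent. In particular $\Lambda$ is finitely presented, so $G$ is a quotient of $\Lambda$ for large $n$. Then $G$ has a nilpotent subgroup of bounded index, which is false.
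\end{proof}

\begin{proof}[Proof of Corollary \ref{lawcor}]
We follow \cite{KozTho} and \cite{BraTho}. Let $\ell\in\{n-1,n\}$ be odd, so that the $\ell$-cycles form a proportion at least $1/n$ of $G$. The lazy walk on a two-generator Cayley graph of diameter $D$ has spectral gap at least an absolute constant times $D^{-2}$ \cite{DiaSal}. By Theorem \ref{mainthm}, a lazy random word of length $O_\delta(n^{2C+1}\log n)$ therefore evaluates to an $\ell$-cycle at any given admissible pair with probability at least $1/2n$.

There are at most $n!^2$ pairs. By a union bound, there are $m=O(n^2\log n)$ non-trivial words $w_1,\ldots,w_m$ of this length such that some $w_i^\ell$ vanishes at each admissible pair. By \cite[Lemma 2.2]{KozTho}, there is a non-trivial word of length at most $16m^2\max_i|w_i^\ell|$ which vanishes wherever one of the $w_i^\ell$ does.
\end{proof}

\appendix

\section{Entropy of Random Permutations} \label{theappendix}

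Here we prove Proposition \ref{entropyprop}. We write $H$ for Shannon entropy. We use the chain rule, the data-processing inequality for relative entropy, and Fano's inequality, all of which may be found in \cite{CovTho}.

\subsection{The Entropy Profile}

Let $Y$ be uniform on $E\subseteq B(Tr)$, and let $p_1,p_2,\ldots$ be independent uniform points. Let $\xi_i$ be the list of pairs $(p_a,p_aY)$ for $a\leq i$, and put
\[ \phi_i=H(p_{i+1}Y\mid p_{i+1},\xi_i)=H(Y\mid\xi_i)-H(Y\mid\xi_{i+1}). \]
Conditioning reduces entropy, so $L\geq\phi_0\geq\phi_1\geq\cdots$. By (\ref{slow}), $\sum_i\phi_i\leq\sqrt{T}\,h$. Put $\lambda_0=\eta/(16\sqrt{T})$.

The next lemma says that little entropy is revealed while $\phi_i$ stays near a value much smaller than $L$. Otherwise a product of independent copies of $Y$ would have too much entropy.

\begin{lem} \label{flatlem}
Suppose that $\phi=\phi_i\geq\lambda_0$ and $\phi_{i+m-1}\geq0.99\,\phi$. Then
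\[ m\phi\leq22\sqrt{T\phi/L}\;h. \]
\end{lem}

\begin{proof}
Put $s=\lceil8L/\phi\rceil$, so that $s\leq9L/\phi=O(L)$. Let $(\xi^{(a)},Y_a)$, for $1\leq a\leq s$, be independent copies of $(\xi_i,Y)$, and let $u_1,\ldots,u_s$ be shuffles. Write $\Theta$ for the collection of all $\xi^{(a)}$ and $u_a$. Define doubly stochastic matrices by
\[ P_a(x,z)=\PP[xY_a=z\mid\xi^{(a)}],\qquad R_a=U_1P_1\cdots U_aP_a, \]
where $U_a$ is the permutation matrix of $u_a$ and $R_0$ is the identity.

\medskip
\emph{One point.} Let $x_0$ be uniform, and put $x_a'=x_{a-1}u_a$ and $x_a=x_a'Y_a$. We claim that
\begin{equation} \label{psieqn}
\Psi:=\EE[-\log R_s(x_0,x_s)]\geq0.3\,L.
\end{equation}
Put $b_a=-\log P_a(x_a',x_a)$ and $b=b_1+\cdots+b_s$. Condition on all the $\xi^{(a)}$, $x_a$ and $x_a'$. The $u_a$ remain independent, and $u_a$ is conditioned only on $x_{a-1}u_a=x_a'$. For $x\neq x_{a-1}$, the point $xu_a$ therefore takes each value with probability at most $2/n$. Now
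\[ R_a(x_0,x_a)=R_{a-1}(x_0,x_{a-1})e^{-b_a}+\sum_{x\neq x_{a-1}}R_{a-1}(x_0,x)P_a(xu_a,x_a). \]
The sum has conditional expectation at most $2/n$, because the matrices are doubly stochastic. By induction, $R_s(x_0,x_s)$ has conditional expectation at most $e^{-b}+2s/n\leq e^{-b}+e^{-L/2}$. Jensen's inequality gives
\[ \Psi\geq\EE\min(b,L/2)-\log2\geq\tfrac{L}{2}\big(1-\EE e^{-b/L}\big)-\log2. \]

For an independent uniform point $x$, the variable $b^*=-\log P_a(x,xY_a)$ has mean $\phi$ and satisfies $\PP[b^*\geq w]\leq ne^{-w}$. Hence $\EE\min(b^*,2L)\geq\phi-1/n$. Since $1-e^{-w}\geq w/3$ on $[0,2]$, we obtain $\EE(1-e^{-b^*/L})\geq\phi/4L$. Given the earlier steps, $x_a'$ takes each value with probability at least $1/2n$, independently of $(\xi^{(a)},Y_a)$. Therefore
\[ \EE e^{-b/L}\leq(1-\phi/8L)^s\leq1/e, \]
and (\ref{psieqn}) follows.

\medskip
\emph{Many points.} Let $\Sigma_0$ be uniform in $\Omega^m$, and put $\Sigma_a=\Sigma_{a-1}u_aY_a$. Given $\Theta$, this is a Markov chain in which every $\Sigma_a$ is uniform. Compare it with the chain, also started uniformly, whose $m$ coordinates move independently at step $a$ according to $U_aP_a$.

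Averaged over $\Theta$, step $a$ contributes
\[ m\phi-(\phi_i+\cdots+\phi_{i+m-1})\leq0.01\,m\phi \]
to the relative entropy of the first chain with respect to the second. The averaged relative entropy between the two laws of $(\Sigma_0,\Sigma_s)$ is $m\Psi-H(\Sigma_s\mid\Sigma_0,\Theta)$. By data processing and (\ref{psieqn}),
\[ H(\Sigma_s\mid\Sigma_0,\Theta)\geq m\Psi-0.01\,sm\phi\geq0.3\,mL-0.09\,mL\geq mL/5. \]
On the other hand, $\Sigma_s$ is the image of $\Sigma_0$ under an element of $B(2sTr)$. By (\ref{slow}), the left side is at most $\sqrt{18TL/\phi}\;h$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{entropyprop}}

Let $i_1$ be the first index with $\phi_{i_1}<\lambda_0$. Let $Y'$ be a conditionally independent copy of $Y$ given $\xi_{i_1}$, and let $p$ be an independent uniform point. Two independent samples from a distribution differ with probability at most its entropy. Together with (\ref{hyp}), this gives
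\[ \PP[Y\neq Y']\leq4\,\PP[pY\neq pY']\leq4\lambda_0. \]
By Fano's inequality,
\[ H(Y\mid\xi_{i_1})\leq H(Y\mid Y')\leq\log2+4\lambda_0\sqrt{T}\,h\leq\eta h/2. \]

By monotonicity, $\phi_{Mj}\leq\sqrt{T}\,h/(Mj)\leq\lambda$, where $\lambda=\sqrt{T}\,L/M$. Divide the indices $Mj\leq i<i_1$, if there are any, into intervals on which $0.99^{a+1}\lambda<\phi_i\leq0.99^a\lambda$, for $a=0,1,2,\ldots$. Applying Lemma \ref{flatlem} to each interval,
\[ \sum_{Mj\leq i<i_1}\phi_i\leq22\sqrt{T\lambda/L}\;h\sum_{a\geq0}0.99^{a/2}\leq4400\,T^{3/4}M^{-1/2}h. \]
This is at most $\eta h/2$ for a large constant $M$, and then $H(Y\mid\xi_{Mj})\leq\eta h$. With $\Sigma=(p_1,\ldots,p_{Mj})$ we conclude that
\[ \EE\log|\Sigma E|\geq H(\Sigma Y\mid\Sigma)=H(Y)-H(Y\mid\xi_{Mj})\geq\log|E|-\eta h, \]
as required. \qed

\end{document}
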